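\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}{Definition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\begin{document}

\title{Diffusivity-independent decay and mixing for time-periodic,\\ $C^{1,\beta}$ velocity fields on $\T^2$}
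\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a time-periodic, divergence-free velocity field on $\T^2$, smooth in time and $C^{1,\beta}$ in space for some $\beta>0$, that mixes passive scalars exponentially fast, uniformly in the diffusivity $\nu$. Its dissipation time has the optimal order $|\log\nu|$, and its asymptotic $L^2$ decay rate is bounded above and below independently of small $\nu$. We also prove uniform mixing and a $\nu$-independent decay rate for the Lipschitz alternating shear flow of Elgindi, Liss and Mattingly at every real amplitude $\alpha>2$. The threshold $2$ cannot be lowered.
\end{abstract}

\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

A scalar that is stirred by an incompressible flow $u$ on $\T^2=\R^2/\Z^2$ and diffuses with diffusivity $\nu\in[0,1]$ obeys
\begin{equation}\label{eq:AD}
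\partial_t f+u\cdot\nabla f=\nu\Delta f,\qquad f|_{t=0}=f_0 .
\end{equation}
Let $S_\nu(t)$ be the solution operator on mean-zero functions in $L^2$, and let $t_{\rm dis}(\nu)$ be the first time at which $\|S_\nu(t)\|\le 1/2$. For a uniformly Lipschitz flow, gradients grow at most exponentially, so $t_{\rm dis}(\nu)\gtrsim|\log\nu|$ as $\nu\to0$. We are interested in time-periodic flows that attain this bound, in how regular they can be, and in how fast the scalar decays after time $t_{\rm dis}$.

Our flows alternate between two shears. Fix a bounded function $\chi\ge0$ on $[0,1]$ with integral one. For a Lipschitz \emph{profile} $F:\T\to\R$, let $u_F$ be the field of period one in time given by
\begin{equation}\label{eq:uF}
u_F(t,x,y)=\begin{cases}\big(0,\,-2\chi(2t)F(x)\big),& t\in[0,1/2),\\ \big(-2\chi(2t-1)F(y),\,0\big),& t\in[1/2,1).\end{cases}
\end{equation}
It is smooth in time if $\chi\in C_c^\infty(0,1)$. Elgindi, Liss and Mattingly \cite{ELM} studied the tent profile $F_\alpha(x)=\alpha|x-1/2|$, $x\in[0,1]$. For $\alpha$ a sufficiently large even integer they proved
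\begin{equation}\label{eq:ELM}
\|S_\nu(t)\|\le Ce^{-ct/|\log\nu|},
\end{equation}
and also exponential mixing when $\nu=0$. The following property is stronger than both conclusions.

\begin{definition}
A time-periodic, Lipschitz, divergence-free field is a {\bf uniform exponential mixer} if there are $C,\gamma>0$ such that, for all $\nu\in[0,1]$, $t\ge0$ and mean-zero $f_0\in H^1$,
\begin{equation}\label{eq:UM}
\|f(t)\|_{H^{-1}}\le Ce^{-\gamma t}\|f_0\|_{H^1}.
\end{equation}
\end{definition}

\noindent By the energy identity and the $H^1$ growth bound, one unit of time maps $L^2$ to $H^1$ with norm $O(\nu^{-1/2})$. By duality it maps $H^{-1}$ to $L^2$ with the same bound. Hence \eqref{eq:UM} implies
\begin{equation}\label{eq:ED}
\|S_\nu(t)\|\le\min\{1,\;C\nu^{-1}e^{-\gamma t}\}.
\end{equation}
This contains \eqref{eq:ELM}, and it shows that the logarithm is only a delay, after which the decay rate does not degenerate with $\nu$.

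We call a profile \emph{steep} if it is continuous and piecewise linear, with finitely many corners and all slopes of modulus greater than $2$. Our results are as follows.

\begin{theorem}\label{thm:PL}
\emph{(a)} If $F$ is steep, then $u_F$ is a uniform exponential mixer. In particular, \eqref{eq:UM} and \eqref{eq:ED} hold for $F_\alpha$ for every real $\alpha>2$.

\emph{(b)} For $F_\alpha$ one has $t_{\rm dis}(\nu)\ge c\nu^{-1/3}$ if $\alpha=2$, and $t_{\rm dis}(\nu)\ge c\nu^{-1}$ if $1<\alpha<2$, as $\nu\to0$.
\end{theorem}

\begin{theorem}\label{thm:holder}
For every sufficiently large $\alpha$ there is $\beta>0$ such that $F_\alpha$ is a uniform limit of profiles $F\in C^{1,\beta}(\T)$ for which $u_F$ is a uniform exponential mixer.
\end{theorem}

\noindent Taking $\nu=0$, we obtain a $C^{1,\beta}$ area-preserving diffeomorphism of $\T^2$, isotopic to the identity, with exponential decay of correlations.

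The last result shows that the rate in \eqref{eq:ED} has the right order once the profile has enough teeth. Put $F^{(N)}(x)=N^{-1}F(Nx)$.

\begin{theorem}\label{thm:batchelor}
Let $F$ be steep and let $N$ be a sufficiently large integer. Then $u_{F^{(N)}}$ is a uniform exponential mixer, and there are $C,\gamma,\gamma',\nu_0>0$ such that
\begin{equation}\label{eq:two}
C^{-1}e^{-\gamma't}\le\|S_\nu(t)\|\le C\nu^{-1}e^{-\gamma t}\qquad (t\ge0,\ 0<\nu\le\nu_0).
\end{equation}
There is also a $C^{1,\beta}$ profile whose flow is a uniform exponential mixer and satisfies \eqref{eq:two}.
\end{theorem}

\begin{remark}
Three questions are left open. The exponent $\beta$ that we obtain is very small, and we do not know whether a spatially smooth, time-periodic exponential mixer exists on $\T^2$. We do not treat the amplitudes $\alpha\le1$. We do not prove the lower bound in \eqref{eq:two} for the single tent $F_\alpha$.
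\end{remark}

\subsection{Previous results}

\subsubsection{PDE literature}

Exponential mixing at $\nu=0$ gives $t_{\rm dis}\lesssim|\log\nu|^2$ for Lipschitz flows \cite{CZDE,FI}. The estimate \eqref{eq:UM} was proved for stochastic fluid models in \cite{BBPS} and for randomly shifted shears in \cite{CIS}. A $\nu$-independent exponential lower bound on the scalar is one form of the Batchelor scale conjecture; see \cite{MD}. It is known for white-in-time flows \cite{CC,Stacy}. Time-periodic exponential mixers of Sobolev regularity were built in \cite{EZ}, and Lipschitz ones in \cite{ELM,MSW1}. In three dimensions, a smooth autonomous exponential mixer was recently obtained by surgery on an Anosov flow \cite{JZ}.

\subsubsection{Chaotic dynamics literature}

The ergodic theory of piecewise linear shear maps goes back to \cite{Woj}; see also \cite{LW}. Tent shears were studied numerically in \cite{CRWZ}, and \cite{MSW2} shows that the map with $\alpha=2$ mixes only polynomially. Anisotropic norms for piecewise hyperbolic maps were developed in \cite{DL}. Katok's construction \cite{Katok} gives smooth Bernoulli diffeomorphisms of every surface, but it slows the dynamics near fixed points, which prevents exponential mixing. Positive metric entropy for the standard map at large parameters has recently been announced \cite{OAI,Sl}; that property does not imply mixing.

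\subsubsection{Comparison with existing works}

Two papers are closest to Theorem~\ref{thm:PL}. Liss and Mattingly \cite{LM} obtain quantitative mixing for $F_\alpha$ with $\alpha$ large and $\nu=0$. They note that the threshold in $\alpha$ is unknown, and that uniform-in-diffusivity mixing in continuous time is unclear. Coti Zelati, Sorella and Villringer \cite{CZSV} prove a uniform Lasota--Yorke inequality for a dynamo built from $F_\alpha$, with $\alpha$ a large even integer and with long intervals of pure diffusion inserted in each period. They remark that their method should give \eqref{eq:UM} for that modified flow. Like them, we replace the true kernel by a Gaussian away from the corners. We need neither idle intervals nor large $\alpha$ in Theorem~\ref{thm:PL}.

We know of no earlier time-periodic exponential mixer on $\T^2$ of class $C^1$, and no earlier time-periodic flow satisfying \eqref{eq:two}.

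\subsection{Discussion of the proof}

\subsubsection{Probabilistic setup}

We work on $\R^2$ with the maximum norm, and write $\|g\|_{\Lip}=\|g\|_\infty+\Lip g$. Put $\sigma=\sqrt\nu$, and let $X=(X^1,X^2)$ be a standard Brownian motion on $[0,1]$. Define
\begin{align*}
T(x,y)&=(y+F(x),\,x),\\
\Phi(x,y)&=\Big(y+\int_0^1\chi(1-s)F(x+\sigma X^1_s)\,ds+\sigma X^2_1,\ x+\sigma X^1_1\Big),
\end{align*}
and $Pg=\EE\, g\circ\Phi$. Both maps preserve area. If $\Lip F\le A$, then they and their inverses are $(1+A)$-Lipschitz. Let $\iota g(x,y)=g(y,x)$. The stochastic representation of \eqref{eq:AD} reads
\begin{equation}\label{eq:rep}
f(m/2)=\iota^{m+1}g_m,\qquad g_m=P^mg_0,\qquad g_0=\iota f_0 .
\end{equation}
We write $Z_m$ for the Markov chain obtained by iterating independent copies of $\Phi$, and $x_i$ for the first coordinate of $T^iz$. Thus $x_{i+1}=x_{i-1}+F(x_i)$.

\subsubsection{Hyperbolicity and the diffusive layer}

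For steep $F$, the map $T$ is uniformly hyperbolic. The maps $\Phi$ are not, because the noise rounds each corner over a layer of width $\sigma$. We measure $g_m$ by its integrals over unstable segments, in the spirit of \cite{DL}, and add a multiple of $\sigma^{1/2}\|g_m\|_\infty$ to the norm. The added term pays for the layers. It contracts because, by Nash's density bound, the chain is unlikely to meet the layers twice in a short time.

The result is a Lasota--Yorke inequality. As in \cite{KL}, it reduces the theorems to a qualitative property of $T$, here weak mixing. We prove weak mixing by a finite-time version of Hopf's argument, which shows that eigenfunctions have bounded variation.

\subsubsection{Rounding the corners}

The derivative of a $C^1$ profile takes all intermediate values, and uniform hyperbolicity is lost. We take $F'$ to be a H\"older devil's staircase, whose steps of level $k$ lie in very thin layers. The heights of the steps are chosen so that a passage through level $k$ costs a controlled amount of expansion. A constant is then added to $F$ so that, along \emph{every} orbit, the total cost is a small fraction of the elapsed time. The scheme is a form of parameter exclusion as in \cite{BC}, and the choice of heights uses the resolvent technique of multiscale analysis \cite{FS}.

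\subsection{Outline of the article}

Section~\ref{sec:main} derives the theorems from three lemmas. Section~\ref{sec:dyn} proves the two that concern steep profiles, together with a general criterion for the Lasota--Yorke inequality. Section~\ref{sec:holder} constructs the $C^{1,\beta}$ profile. The matrix estimates used there are proved in the appendix.

\section{Proof of Theorems \ref{thm:PL}, \ref{thm:holder} and \ref{thm:batchelor}}\label{sec:main}

\subsection{The Lasota--Yorke inequality}

Fix a set of directions $\cR\subset[-1,1]$ containing $0$, and $\eps_0\in(0,1]$. A \emph{segment} is a set $W=\{z+t(1,r):0\le t\le|W|\}$ with $r\in\cR$, and $\int_Wg$ denotes the integral in $t$. Let $\Delta_hg=g(\cdot+h)-g$. For a bounded Lipschitz function $g:\R^2\to\mathbb C$ and $q\in\{0,\frac14,\frac12\}$, put
\[
|g|_q=\sup_{|W|\le\eps_0}|W|^{-q}\Big|\int_Wg\Big|,\qquad [g]=\frac12\sup_{h\ne0}|h|^{-1/8}|\Delta_hg|_{1/4}.
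\]
Given $\sigma,\eta>0$, define
\[
\|g\|_*=\max\big\{\eps_0^{-1}|g|_0,\ |g|_{1/2},\ [g],\ \eta^{-1}\sigma^{1/2}\|g\|_\infty\big\}.
\]
Subdividing a segment $V$ of arbitrary length gives
\begin{equation}\label{eq:long}
\Big|\int_Vg\Big|\le|V|^q|g|_q+\eps_0^{-1}|V|\,|g|_0\le\big(|V|^q+\eps_0^{q-1}|V|\big)|g|_q .
\end{equation}
Integrating by parts on horizontal segments of length at most $\eps\le\eps_0$ gives
\begin{equation}\label{eq:test}
\Big|\int_{[0,N]^2}g\psi\Big|\le C_N\,\eps^{q-1}|g|_q\big(\|\psi\|_\infty+\eps\Lip\psi\big).
\end{equation}

\begin{definition}
A profile $F$ has {\bf property LY} with directions $\cR$ and constants $\eps_0,\gamma_0,\sigma_0\in(0,1]$ if for each $\sigma\in(0,\sigma_0]$ there is $\eta>0$ such that
\begin{equation}\label{eq:LY}
\|g_m\|_*\le\max\Big\{e^{-\gamma_0m}\|g_0\|_{\Lip},\ \eps_0^{-1}\max_{0\le j\le m}e^{-\gamma_0j}|g_{m-j}|_0\Big\}
\end{equation}
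for all $m\ge0$ and all bounded Lipschitz $g_0$ on $\R^2$.
\end{definition}

Let $F_*$ be a steep profile and $T_*$ its map. We say that $\cR$ is \emph{$F_*$-invariant} if $1/(s+r)\in\cR$ for every $r\in\cR$ and every slope $s$ of $F_*$. The interval $[-1,1]$ is always $F_*$-invariant.

\begin{lemma}\label{lem:steep}
Every steep profile has property LY with $\cR=[-1,1]$.
\end{lemma}

\begin{lemma}\label{lem:holder}
For $\alpha$ large there are $\beta,\eps_0,\gamma_0,\sigma_0>0$ with the following property. There are profiles $F\in C^{1,\beta}$, arbitrarily close to $F_\alpha$ in the uniform norm and with $\Lip F\le\alpha$, that have property LY with these constants and an $F_\alpha$-invariant set of directions.
\end{lemma}

\begin{lemma}\label{lem:inviscid}
Let $F_*$ be steep.

\emph{(a)} If $\cR$ is $F_*$-invariant, then $|g\circ T_*^n|_0\le C|g|_0$ for all $n\ge0$, where $C$ depends only on $F_*$ and $\eps_0$.

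\emph{(b)} For every integer $N\ge1$, the map $T_*$ is weakly mixing on $\R^2/(N\Z)^2$.
\end{lemma}

\subsection{Reduction to a single Fourier mode}

Let $e_p(z)=e^{2\pi ip\cdot z}$. For $\xi$ on the diagonal of $\R^2$, consider functions of the form $e_\xi$ times an $N$-periodic function. This class is preserved by $P$, by its adjoint $P^*\psi=\EE\,\psi\circ\Phi^{-1}$, and by composition with $T_*^{\pm1}$. On it we use the inner product $\langle g,\psi\rangle=N^{-2}\int_{[0,N]^2}g\bar\psi$, and we write $\hat g(\xi+p)=\langle g,e_{\xi+p}\rangle$ for $p\in N^{-1}\Z^2$.

\begin{proposition}\label{prop:mode}
Given a steep profile $F_*$, an integer $N\ge1$ and constants $\eps_0,\gamma_0,\sigma_0$, there are $C,\gamma,\tau>0$ such that the following holds. Suppose that $F$ has property LY with these constants and an $F_*$-invariant set of directions, that $\Lip F\le\Lip F_*$, and that $\|F-F_*\|_\infty,\sigma,|\xi|\le\tau$. If $g_0$ is $e_\xi$ times an $N$-periodic Lipschitz function, then
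\begin{equation}\label{eq:mode}
e^{\gamma m}\|g_m\|_*\le C\max\Big\{\|g_0\|_{\Lip},\ \max_{0\le j\le m}e^{\gamma j}|\hat g_j(\xi)|\Big\}.
\end{equation}
\end{proposition}

\begin{proof}
We always take $\tau\le\sigma_0$. Let $\varphi$ be a Schwartz function of integral one whose Fourier transform is supported in the unit ball, and put $\varphi_R=R^2\varphi(R\,\cdot)$. By the definition of $[g]$,
\begin{equation}\label{eq:moll}
|g-\varphi_R*g|_0\le CR^{-1/8}\|g\|_* .
\end{equation}
Since $\varphi_R*g$ is a trigonometric polynomial,
\begin{equation}\label{eq:weak}
|g|_0\le CR^{-1/8}\|g\|_*+C_R\max_{|p|\le R+1}|\hat g(\xi+p)|.
\end{equation}

We claim that for any $R,\delta>0$ there are $L\ge1$ and $\tau>0$ such that
\begin{equation}\label{eq:claim}
|\langle P^Lg,e_{\xi+p}\rangle|\le\delta\|g\|_*+C|\hat g(\xi)|\qquad(|p|\le R+1).
\end{equation}
First consider $\langle g\circ T_*^L,e_{\xi+p}\rangle$. By \eqref{eq:test}, \eqref{eq:moll} and Lemma~\ref{lem:inviscid}(a), replacing $g$ by $\varphi_{R'}*g$ changes this quantity by at most $\frac\delta3\|g\|_*$, for some $R'$ independent of $L$. The function $\varphi_{R'}*g$ is a finite combination of modes $e_{\xi+p'}$, and by \eqref{eq:test} its coefficients are at most $C_{R'}\|g\|_*$. By weak mixing we can choose $L$ so that the finitely many numbers $\langle e_{p'}\circ T_*^L,e_p\rangle$ with $p'\ne0$ are as small as we wish. By continuity, $\langle e_{\xi+p'}\circ T_*^L,e_{\xi+p}\rangle$ is also small if $\tau$ is small. The mode $p'=0$ contributes at most $C|\hat g(\xi)|$.

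It remains to compare $P^Lg$ with $g\circ T_*^L$. Their difference, paired with $e_{\xi+p}$, equals $\langle g,\psi\rangle$ with $\psi=(P^*)^Le_{\xi+p}-e_{\xi+p}\circ T_*^{-L}$. Here $\Lip\psi\le C_{R,L}$, and $\|\psi\|_\infty\to0$ as $\tau\to0$. Applying \eqref{eq:test} with $q=1/2$, and choosing first $\eps$ and then $\tau$ small, gives $|\langle g,\psi\rangle|\le\frac\delta3\|g\|_*$. This proves \eqref{eq:claim}.

Combining \eqref{eq:weak} and \eqref{eq:claim}, we find $L$ and $\tau$ such that, for $j\ge L$,
\[
|g_j|_0\le\tfrac16\eps_0\big(\|g_j\|_*+\|g_{j-L}\|_*\big)+C|\hat g_{j-L}(\xi)| .
\]
For $j<L$ we have $|g_j|_0\le\|g_0\|_\infty$. Choose $\gamma\le\gamma_0$ with $e^{\gamma L}\le2$. Let $a_m=\max_{j\le m}e^{\gamma j}\|g_j\|_*$, which is finite, and let $b_m$ be the maximum on the right of \eqref{eq:mode}. Then \eqref{eq:LY} gives $a_m\le\frac12a_m+Cb_m$, and \eqref{eq:mode} follows.
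\end{proof}

\subsection{Uniform mixing}\label{sec:um}

\begin{proof}[Proof of Theorems~\ref{thm:PL}(a) and~\ref{thm:holder}]
In the first case take $F_*=F$ and use Lemma~\ref{lem:steep}. In the second take $F_*=F_\alpha$ and use Lemma~\ref{lem:holder}, choosing $F$ within distance $\tau$ of $F_\alpha$. Apply Proposition~\ref{prop:mode} with $N=1$, $\xi=0$ and $g_0$ of mean zero. Together with \eqref{eq:test}, it gives
\[
|\langle g_m,\psi\rangle|\le Ce^{-\gamma m}\|g_0\|_{\Lip}\|\psi\|_{\Lip}\qquad(0<\sigma\le\tau).
\]
The case $\sigma=0$ follows by passing to the limit. Thus $P^m$ decays exponentially from mean-zero $H^3$ to $H^{-3}$. Interpolating with the $L^2$ contraction and using \eqref{eq:rep} gives \eqref{eq:UM} at half-integer times. Other times follow because the evolution over a unit of time is bounded on $H^{-1}$ uniformly in $\nu$. For $\sigma>\tau$, \eqref{eq:UM} follows from the energy identity and the Poincar\'e inequality.
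\end{proof}

\subsection{Lower bounds}

The lower bound in \eqref{eq:two} comes from a mode whose wavelength is much larger than that of the flow. This is the globally controlled regime discussed in \cite{HV}.

\begin{proof}[Proof of Theorem~\ref{thm:batchelor}]
By scaling, the equation for $F^{(N)}$ on $\T^2$ is the equation for $F$ on $\R^2/(N\Z)^2$ with diffusivity $N^2\nu$. Take $F_*$ as in Section~\ref{sec:um}, and let $C,\gamma,\tau$ be given by Proposition~\ref{prop:mode} for period one. Put $\xi=(1/N,1/N)$, $g_0=e_\xi$ and $\mu_m=|\hat g_m(\xi)|$. The formula for $\Phi$ gives $\|P^*e_\xi-e_\xi\|_{\Lip}\le C/N$. Hence, by \eqref{eq:test},
\[
|\mu_m-\mu_{m-1}|\le CN^{-1}\|g_{m-1}\|_* .
\]
Suppose that $e^{\gamma j}\mu_j$ is nondecreasing for $j\le m-1$. Since $\mu_0=1$, \eqref{eq:mode} gives $\|g_{m-1}\|_*\le C\mu_{m-1}$. Therefore $\mu_m\ge(1-C/N)\mu_{m-1}\ge e^{-\gamma}\mu_{m-1}$ for large $N$. By induction, $\mu_m\ge e^{-\gamma m}$ for all $m$ and all $\sigma\le\tau$. The function $e_\xi$ is $N$-periodic with mean zero, and $\|S_\nu(t)\|$ is nonincreasing, so this proves the lower bound.

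Uniform mixing on $\R^2/(N\Z)^2$ follows as in Section~\ref{sec:um}, using Proposition~\ref{prop:mode} for period $N$. In the $C^{1,\beta}$ case, $N$ depends only on $F_\alpha,\eps_0,\gamma_0,\sigma_0$. We may therefore choose $F$ after $N$, close enough to $F_\alpha$ for both applications of the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:PL}(b)]
After translating by $1/2$, orbits satisfy $x_{i+1}=x_{i-1}+\alpha\dist(x_i,\Z)$. Direct substitution gives the following periodic orbits modulo $1$. Neither meets a corner.
\begin{itemize}
\item For $\sqrt2<\alpha\le2$, take $(a,-a,b,-b)$ with $a^{-1}=\alpha(\alpha+2)$ and $b=(1+\alpha)a<1/2$. The derivative of $T^4$ is the square of a matrix of determinant $1$ and trace $2-\alpha^2$.
\item For $1<\alpha\le\sqrt2$, take $(a,-a,b,c,-c,-b)$ with $a^{-1}=\alpha(1+\alpha)^2$, $b=(1+\alpha)a$ and $c=(\alpha^2+\alpha-1)a$, all in $(0,1/2)$. The derivative of $T^6$ has trace $2-\alpha^2(\alpha^2-1)^2\in[0,2)$.
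\end{itemize}
Near the orbit the return map is affine. It is conjugate to a rotation if $\alpha<2$ and to a shear if $\alpha=2$. Let $\phi$ solve \eqref{eq:AD} with $\nu=0$ and the same data as $f$. An energy estimate gives
\[
\|f(t)-\phi(t)\|_{L^2}^2\le\frac\nu2\int_0^t\|\nabla\phi(s)\|_{L^2}^2\,ds .
\]
If $\alpha<2$, take mean-zero data supported near the periodic point and constant on the invariant ellipses. The right side is then at most $C\nu t\|f_0\|_{L^2}^2$. If $\alpha=2$ and $t\ge1$, take a mean-zero bump adapted to a rectangle of small fixed length along the shear and of width comparable to $1/t$. It stays in the affine region up to time $t$, and the right side is at most $C\nu t^3\|f_0\|^2_{L^2}$. Since $\phi$ conserves its $L^2$ norm, both claims follow.
\end{proof}

\section{Dynamics estimates}\label{sec:dyn}

Throughout this section $\Lip F\le A$ with $A\ge2$. For a finite sequence of slopes $w=s_1\cdots s_n$, which we call a \emph{word}, put
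\[
M(s)=\begin{pmatrix}s&1\\1&0\end{pmatrix},\qquad M_w=M(s_n)\cdots M(s_1),\qquad M_w(1,r)=J_w(r)\,(1,r_w).
\]
The word of a point $z$ has letters $s_i=F'(x_{i-1})$, so that $DT^n(z)=M_w$. A \emph{piece of order $n$} is a segment along whose interior each of $x_0,\dots,x_{n-1}$ stays in an open interval on which $F$ is affine. On a piece, the word is constant and $T^n$ is affine.

If $|s|\ge1+\Lambda$ with $\Lambda>1$, then $M(s)$ maps the cone $\{|v_2|\le|v_1|\}$ into $\{|v_2|\le|v_1|/\Lambda\}$ and expands its vectors by at least $\Lambda$. The same holds for $M(s)^{-1}$ with the coordinates exchanged. For a steep profile we fix such a $\Lambda$.

\subsection{Complexity and weak mixing}

\begin{lemma}\label{lem:complexity}
Let $F$ be steep. For each $n$ there is $\eps>0$ such that every segment of length at most $\eps$ is a union of at most $2n+1$ pieces of order $n$.
\end{lemma}

\begin{proof}
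Let $S=\{(x,y):x\text{ is a corner of }F\}$, a union of vertical lines. Since $T^i$ is a piecewise affine homeomorphism, $T^{-i}S$ meets a small disc about any point either in two radii or not at all. By periodicity and compactness, every short segment lies in a disc that meets $\bigcup_{i<n}T^{-i}S$ in at most $2n$ radii. Along a segment, each $x_i$ is piecewise affine with slopes of modulus at least one. So the segment meets each radius at most once.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:inviscid}]
We drop the subscript $*$.

(a) Choose $n$ with $2n+1\le\Lambda^n/2$, and let $\eps$ be given by Lemma~\ref{lem:complexity}. Suppose that $|\int_Wg|\le a+b|W|$ for all segments. Changing variables on each piece gives $|\int_Wg\circ T^n|\le a/2+b|W|$ when $|W|\le\eps$. Hence $|\int_Wg\circ T^n|\le a/2+(b+a/(2\eps))|W|$ for all segments. By \eqref{eq:long} we may start from $a=|g|_0$ and $b=a/\eps_0$, and both constants stay bounded under iteration. Fewer than $n$ further steps cost a bounded factor.

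(b) Suppose that $g\circ T=\lambda g$ with $|\lambda|=1$. We must show that $g$ is constant. Since $|g|$ is invariant, we may truncate and assume that $g$ is bounded. We first show that $g\in BV$.

Fix $h\in\R^2$ and $n\ge1$. For almost every $z$ we can write $h=h^u+h^s$, where $h^u$ is parallel to $DT^n(T^{-n}z)(1,0)$ and $h^s$ is parallel to $DT^n(z+h)^{-1}(0,1)$. By the cone conditions, $|h^u|,|h^s|\le K|h|$ with $K$ depending only on $\Lambda$. Call $z$ \emph{good} if
\[
\dist(T^{-i}z,S)>K|h|\Lambda^{-i}\quad\text{and}\quad\dist(T^i(z+h),S)>K|h|\Lambda^{-i}\qquad(0\le i\le n).
\]
The other points have measure at most $C|h|$, uniformly in $n$. For good $z$ put $\pi(z)=z+h^u=z+h-h^s$. By induction on $i\le n$,
\[
T^{-i}\pi(z)=T^{-i}z+DT^{-i}(z)h^u,\qquad T^i\pi(z)=T^i(z+h)-DT^i(z+h)h^s,
\]
and both displacements are at most $K|h|\Lambda^{-i}$. So $\pi(z)$ has the same $n$ past slopes as $z$ and the same $n$ future slopes as $z+h$. These slopes determine $h^u$. Thus $\pi$ is an injective piecewise translation, and it preserves measure.

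Take a Lipschitz $\phi$ with $\|g-\phi\|_{L^1}\le\delta$. The functions $g^\pm=\lambda^{\mp n}\phi\circ T^{\pm n}$ are also within $\delta$ of $g$ in $L^1$. For good $z$,
\[
|g^-(z)-g^-(\pi z)|+|g^+(\pi z)-g^+(z+h)|\le2K|h|\Lambda^{-n}\Lip\phi .
\]
Hence $\|\Delta_hg\|_{L^1}\le4\delta+C|h|(\Lambda^{-n}\Lip\phi+\|g\|_\infty)$. Letting $n\to\infty$ and then $\delta\to0$ shows that $g\in BV$.

Let $g'$ be the real or imaginary part of $g$. The total variation of $g'\circ T^n$ is bounded uniformly in $n\in\Z$. By the coarea formula and the theorems of De Giorgi and Federer \cite[Theorems 3.40, 3.59, 3.61]{AFP}, the total variation of $g'$ equals $\int\mathcal H^1(\Gamma_t)\,dt$. Here $\Gamma_t$ is the essential boundary of $\{g'>t\}$, and it is rectifiable for almost every $t$. Bi-Lipschitz maps preserve essential boundaries. Every direction lies in one of the two cones, and $T^{\pm n}$ is affine on each of finitely many closed polygons. Therefore
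\[
\mathcal H^1(T^n\Gamma_t)+\mathcal H^1(T^{-n}\Gamma_t)\ge\tfrac12\Lambda^n\mathcal H^1(\Gamma_t).
\]
Integrating in $t$ and letting $n\to\infty$ shows that $g'$ has zero variation.
\end{proof}

\subsection{Gaussian approximation}

Let $X_n^*$ be the maximum of the uniform norms of the first $n$ Brownian paths, so that $\EE X_n^*\le4n$. Since $|\Phi-T|\le(1+A)\sigma\|X\|_\infty$, the chain started at $z$ satisfies
\begin{equation}\label{eq:dev}
|Z_i-T^iz|\le\tfrac32(1+A)^i\sigma X_i^* .
\end{equation}
We also have
\begin{equation}\label{eq:grad}
\Lip(Pg)\le(2+A)\sigma^{-1}\|g\|_\infty .
\end{equation}
Indeed, when the starting point moves by $h$, replace $X^1_s$ by $X^1_s-sh_1/\sigma$. By the Cameron--Martin formula this changes the law by at most $|h|/\sigma$ in $L^1$. It restores the second coordinate of $\Phi$. It leaves an error of at most $(1+A)|h|$ in the first coordinate, which is independent of $X^2_1$ and is absorbed by shifting that Gaussian.

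\begin{lemma}\label{lem:gauss}
For each word $w$ of length $n$ there is a Gaussian vector $\zeta_w$ with the following properties. Suppose that $z$ has word $w$ and that $F$ is affine on $(x_i-d,x_i+d)$ for $0\le i<n$. Then
\begin{equation}\label{eq:gauss}
\big|P^ng(z)-\EE g(T^nz+\sigma\zeta_w)\big|\le2\|g\|_\infty\,\PP\big((1+A)^n\sigma X_n^*\ge d\big).
\end{equation}
If moreover $w=s_1w'$ and $M_{w'}(1,0)=J(1,r)$ with $r\in\cR$, then
\begin{equation}\label{eq:smooth}
\eta^{-1}\sigma^{1/2}|P^ng(z)|\le\Big(\eta^{-1}\big(|J|^{-1/2}+\sigma^{1/2}\big)+8n(1+A)^n\frac\sigma d\Big)\|g\|_* .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $(1+A)^n\sigma X_n^*<d$. By \eqref{eq:dev}, step $i+1$ evaluates $F$ only on $(x_i-d,x_i+d)$. Hence $Z_n=T^nz+\sigma\zeta_w$, where
\[
\zeta_w=\sum_{i=1}^nM(s_n)\cdots M(s_{i+1})\Big(s_i\int_0^1\chi(1-s)X^{i,1}_s\,ds+X^{i,2}_1,\ X_1^{i,1}\Big)
\]
and $(X^{i,1},X^{i,2})$ is the $i$th Brownian path. This proves \eqref{eq:gauss}.

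The vector $\zeta_w$ is the sum of $X_1^{1,2}J(1,r)$ and an independent vector. A standard Gaussian is a mixture of the uniform laws on $[-\varrho,\varrho]$, where $\varrho$ is the length of a standard Gaussian in $\R^3$, and $\EE\varrho^{-2}=1$. So \eqref{eq:long} gives
\[
|\EE g(T^nz+\sigma\zeta_w)|\le(\sigma|J|)^{-1/2}|g|_{1/2}+\eps_0^{-1}|g|_0 .
\]
Now \eqref{eq:smooth} follows from \eqref{eq:gauss} and Markov's inequality.
\end{proof}

The next lemma controls the uniform norm without any assumption on how orbits return to the corners.

\begin{lemma}\label{lem:nash}
Given $A,\Lambda>1$, $p$ and $\eta$, there are $L$ and $\sigma_0$ such that the following holds for $\sigma\le\sigma_0$. Let $\Gamma\subset\T$ be a union of $p$ closed intervals of length at most $\sigma$. Suppose that on each component of $\T\setminus\Gamma$ the profile $F$ is affine, with a slope $s$ such that $|s|\ge1+\Lambda$ and $1/(s+r)\in\cR$ for $r\in\cR$. Then $\eta^{-1}\sigma^{1/2}\le1/2$, and
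\[
\eta^{-1}\sigma^{1/2}\|g_m\|_\infty\le\tfrac12\max_{1\le j\le L}\|g_{m-j}\|_*\qquad(m\ge L).
\]
\end{lemma}

\begin{proof}
Choose $n$, then $R$, then $\sigma_0$, so that each of $\eta^{-1}\Lambda^{-(n-1)/2}$, $8n(1+A)^n/R$ and $\eta^{-1}\sigma_0^{1/2}$ is at most $1/10$. Call $z$ \emph{bad} if $\dist(x_i,\Gamma)\le R\sigma$ for some $i<n$. At every other point, the right side of \eqref{eq:smooth} is at most $\frac3{10}\|g\|_*$. We claim that there is $L'$ such that, for small $\sigma$ and every starting point,
\begin{equation}\label{eq:twobad}
\PP(Z_{L'}\text{ and }Z_{L'+n}\text{ are both bad})\le1/5 .
\end{equation}
The lemma then holds with $L=L'+2n$. To see this, stop the chain at time $L'$ if $Z_{L'}$ is not bad, and at time $L'+n$ otherwise. Apply \eqref{eq:smooth} at the stopping point if it is not bad, and the maximum principle if it is.

By \eqref{eq:dev} there is $R'$ with the following property. Outside an event of probability $1/10$, if both points are bad, then the $T$-orbit of $Z_{L'}$ comes within $R'\sigma$ of $\Gamma$ at two different times less than $2n$. The points whose orbits do so have area at most $C\sigma^2$ in $\T^2$. Indeed, let $i<j$ be the first two such times. By invariance of area we may assume that $i=0$, and then $x_0$ lies in a set of measure $C\sigma$. For fixed $x_0$, the values of $x_1\in\T$ for which $x_1,\dots,x_{j-1}\notin\Gamma$ form boundedly many intervals. On each of them, $x_j$ is affine in $x_1$ with slope of modulus between $1$ and $(1+A)^j$. This gives the second factor $C\sigma$.

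Nash's estimate \cite{Nash} uses only the energy identity and $L^1$ contraction, so it holds with any divergence-free drift. It bounds the density of $Z_{L'}$ on $\T^2$ by $C(1+(\sigma^2L')^{-1})$. The probability in \eqref{eq:twobad} is therefore at most $1/10+C(\sigma^2+1/L')$, with $C$ independent of $L'$. Take $L'$ large and decrease $\sigma_0$.
\end{proof}

\subsection{Induction on scales}

The following criterion allows the number of time steps to depend on the scale. Let $\gamma_0\in(0,1]$ and $\sigma_0\le\eps_0$. Let $\eps_0>\eps_1>\cdots$ tend to zero; we allow the list to stop at $\eps_1=0$. For each $k$ with $\eps_k>0$, suppose we are given integers $n_k,L_k,Q_k\ge1$ and numbers $J_k\ge1$, $c_k\in(0,1]$, $\omega_k\ge0$, $\eta_k>0$, with $\eta_k$ nonincreasing. Put
\[
E_k=e^{\gamma_0n_k},\qquad C_k=Q_k(1+A)^{n_k}/c_k .
\]

\begin{proposition}\label{prop:crit}
There is an absolute constant $\kappa\in(0,1/10)$ such that $F$ has property LY if the following hold for each $k$.
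\begin{itemize}
\item[\rm(H1)] Every segment with direction $r\in\cR$ and length at most $\eps_k$ is covered, except for a total length $\omega_k$, by at most $Q_k$ nonoverlapping pieces contained in it, of orders between $1$ and $n_k$. The word $w$ of each piece satisfies $r_w\in\cR$ and $|J_w(r)|\ge J_k$, and $|J_{w'}(r)|\ge c_k$ for each prefix $w'$ of $w$.
\item[\rm(H2)] The numbers $E_k(Q_k/J_k)^{1/8}$, $E_kC_k^2\eps_k^{1/2}$ and $E_kC_k^2\eta_k$ are at most $\kappa$, and $\omega_k\le(\kappa/Q_k)^4\eps_{k+1}$.
\item[\rm(H3)] If $\eps_{k+1}<\sigma\le\min(\eps_k,\sigma_0)$ and $\eta=\eta_k$, then $\eta^{-1}\sigma^{1/2}\le e^{-\gamma_0L_k}$ and
\[
\eta^{-1}\sigma^{1/2}\|g_m\|_\infty\le e^{-\gamma_0L_k}\max_{1\le j\le L_k}\|g_{m-j}\|_*\qquad(m\ge L_k).
\]
\end{itemize}
\end{proposition}

\begin{proof}
Fix $\sigma$ and take $\eta$ as in (H3). Implied constants in this proof are absolute. We prove \eqref{eq:LY} by induction on $m$, normalizing its right side to be $1$. Thus
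\[
\|g_0\|_{\Lip}\le e^{\gamma_0m},\qquad|g_m|_0\le\eps_0,\qquad\|g_{m-j}\|_*\le e^{\gamma_0j}\quad(1\le j\le m).
\]
By (H3), using the maximum principle when $m$ is less than the time $L_k$ appearing there, we have $\|g_m\|_\infty\le\eta\sigma^{-1/2}$. It remains to bound $|g_m|_{1/2}$ and $[g_m]$.

Let $W$ be a segment with direction $r$, and now let $k$ be the index with $\eps_{k+1}<|W|\le\eps_k$. Note that $\eta\le\eta_k$ if $\sigma<|W|$. Suppose that $m\ge n_k$, and let $V$ be a piece as in (H1), of order $n$ and with word $w$. Write $J_V=|J_w(r)|$. At a point of $V$ at distance $t$ from its ends, \eqref{eq:gauss} holds with $d=c_kt$. Integrating in $t$ and changing variables gives
\begin{equation}\label{eq:piece}
\int_Vg_m=\frac1{J_V}\,\EE\int_{T^nV+\sigma\zeta_w}g_{m-n}+O\big(Q_k^{-1}E_kC_k^2\,\eta\sigma^{1/2}\big).
\end{equation}
The image $T^nV$ is a segment of length $J_V|V|$. By H\"older's inequality,
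\begin{equation}\label{eq:sum}
\sum_VJ_V^{-1}(J_V|V|)^q\le(Q_k/J_k)^{1-q}|W|^q .
\end{equation}
The part of $W$ not covered by pieces consists of at most $Q_k+1$ segments, each of length at most $\omega_k$.

\emph{Step 1: $|g_m|_{1/2}\le1$.} If $|W|\le\sigma$, the uniform bound gives $|\int_Wg_m|\le|W|^{1/2}$. If $m<n_k$, the same follows from $\|g_m\|_\infty\le E_k$. Otherwise \eqref{eq:long}, \eqref{eq:piece}, \eqref{eq:sum} and (H2) give
\begin{align*}
\Big|\int_Wg_m\Big|&\lesssim E_k(Q_k/J_k)^{1/2}|W|^{1/2}+E_k|W|+E_kC_k^2\eta_k\sigma^{1/2}+Q_k\omega_k^{1/2}|g_m|_{1/2}\\
&\lesssim\kappa\,(1+|g_m|_{1/2})\,|W|^{1/2}.
\end{align*}
For small $\kappa$ we get $|g_m|_{1/2}\le\max\{1,\frac12(1+|g_m|_{1/2})\}$. Since $|g_m|_{1/2}$ is finite, it is at most $1$.

\emph{Step 2: $[g_m]\le1$.} Put $I=|\int_W\Delta_hg_m|$. In three cases the bound $I\le2|W|^{1/4}|h|^{1/8}$ is immediate. If $|h|\ge|W|^2$, it follows from Step 1. If $|h|<|W|^2$ and $m<n_k$, it follows from $\Lip g_m\le E_kC_k$. If $|h|\le\sigma^2$ and $m\ge1$, it follows from \eqref{eq:grad}, which gives
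\[
I\le(2+A)e^{\gamma_0}\eta\,\sigma^{-3/2}|h||W|\le|h|^{1/4}|W|.
\]

So assume that $m\ge n_k$ and $\sigma^2<|h|<|W|^2$. Remove a length $C_k|h|$ from both ends of each piece $V$, and call the remainder $V'$. By Step 1, the removed parts contribute $O(C_k^2|h|^{1/2})$ to $I$. Both $V'$ and $V'+h$ are pieces with word $w$, and $T^n(V'+h)=T^nV'+M_wh$. So \eqref{eq:piece} applies to both, with the same $\zeta_w$.

Write $M_wh=t(1,r_w)+(0,h')$. Then $|t|\le C_k|h|$, and $|h'|\le2|h|/J_k$ because $|\det M_w|=1$. Sliding a segment along itself by $t$ changes the integral of $g_{m-n}$ by at most $2E_k|t|^{1/2}$. To the transverse shift $(0,h')$ we apply the bound $[g_{m-n}]\le E_k$, together with \eqref{eq:long} and \eqref{eq:sum} for $q=1/4$. Altogether,
\[
I\lesssim E_kJ_k^{-1/8}|W|^{1/4}|h|^{1/8}+E_kC_k^2\big(|h|^{1/2}+\eta_k\sigma^{1/2}\big)+Q_k\omega_k^{1/4}|h|^{1/8}[g_m].
\]
In the present range, $|h|^{1/2}\le\eps_k^{1/2}|W|^{1/4}|h|^{1/8}$ and $\sigma^{1/2}\le|W|^{1/4}|h|^{1/8}$. By (H2), $I\lesssim\kappa(1+[g_m])|W|^{1/4}|h|^{1/8}$. We conclude as in Step 1.
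\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:steep}]
We use a single scale, so $\eps_1=0$. Put $Q_0=2n_0+1$, $J_0=\Lambda^{n_0}$, $c_0=1$ and $\omega_0=0$, where $n_0$ is so large that $2(Q_0/J_0)^{1/8}\le\kappa$. Choose $\eps_0$ small enough for Lemma~\ref{lem:complexity}, and require $2C_0^2\max(\eps_0^{1/2},\eta_0)\le\kappa$. Take $L_0$ and $\sigma_0\le\eps_0$ from Lemma~\ref{lem:nash}, with $\Gamma$ the set of corners. Finally choose $\gamma_0$ with $e^{\gamma_0\max(n_0,L_0)}\le2$. Then (H1)--(H3) hold.
\end{proof}

\section{Construction of the $C^{1,\beta}$ profile}\label{sec:holder}

This section proves Lemma~\ref{lem:holder}. We choose $\alpha$ large, then an integer $D$ large depending on $\alpha$, and then an arbitrary integer $B$ that is large depending on both. For $k\ge0$ put
\[
B_k=D^kB,\qquad\lambda_k=B_{k+7},\qquad\rho_k=e^{-\lambda_k},\qquad\delta_k=2\alpha2^{-B_k}.
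\]

\subsection{The slopes}

The letters of \emph{level} $0$ are $\pm\alpha$. The letters of level $k\ge1$ are
\[
-\alpha+t_k+i\delta_k,\qquad0\le i<2^{B_k},
\]
where $t_k\in(0,\delta_k)$ is chosen below so that different levels are disjoint. Let $\#_j(w)$ be the number of letters of $w$ of level at least $j$. A subword always consists of consecutive letters.

\begin{definition}
A word is {\bf admissible} if every subword $v$ satisfies
\[
\sum_{j=1}^kB_j\#_j(v)\le\frac{|v|}D+5B_k\qquad\text{for all }k\ge1 .
\]
It is {\bf clean} if it is admissible and every suffix $v$ satisfies $\sum_{j\ge1}B_j\#_j(v)\le|v|/D$. We write $\cA_k$ for the set of admissible words whose letters have level at most $k$.
\end{definition}

A clean word followed by an admissible word is admissible, and a concatenation of clean words is clean.

For $w=s_1\cdots s_n$, let $H_w$ be the $n\times n$ matrix given by
\[
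(H_wy)_i=y_{i-1}+s_iy_i-y_{i+1},\qquad y_0=y_{n+1}=0,
\]
and put $K(w)=\det H_w$. Matrix norms are those induced by the maximum norm. With $\one=(1,\dots,1)$, define
\[
\Theta(w',w'')=1-(H_{w'}^{-1}\one)_{|w'|}+(H_{w''}^{-1}\one)_1 .
\]
For the empty word, $K=1$ and the corresponding term of $\Theta$ is omitted. The next two lemmas are proved in the appendix.

\begin{lemma}\label{lem:slopes}
There are an absolute constant $C_*$ and a choice of the $t_k$ such that, for all $k\ge0$ and $w,w',w''\in\cA_k$,
\[
\text{\rm(i)}\ \ \|H_w^{-1}\|\le e^{C_*B_k},\qquad\text{\rm(ii)}\ \ |K(w)|\ge e^{-B_{k+1}}(\alpha/2)^{|w|},\qquad\text{\rm(iii)}\ \ |\Theta(w',w'')|\ge e^{-B_{k+1}}.
\]
\end{lemma}

For an admissible word $v$ define $r(v)$ by $M_v(1,0)=K(v)(1,r(v))$, and let $\cR=\{r(v):v\text{ clean}\}$. Then $0\in\cR$, and $r_w\in\cR$ whenever $r\in\cR$ and $w$ is clean. In particular $\cR$ is $F_\alpha$-invariant.

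\begin{lemma}\label{lem:dir}
We have $\cR\subset[-1,1]$. Moreover $|J_w(r)|\ge e^{-2B_{k+1}}(\alpha/2)^{|w|}$ for all $r\in\cR$ and $w\in\cA_k$.
\end{lemma}

\subsection{The staircase}

We define piecewise linear profiles $G_k$, with sets of corners $\cC_k$, starting from $G_0=F_\alpha$. Let $c$ be a corner of $G_{k-1}$. Replace the jump of $G_{k-1}'$ at $c$ by a monotone step function that passes through every letter of level $k$ lying between the two slopes. Space its jumps at distance $\rho_k^32^{-B_k}$, and place them so that their barycenter, weighted by the sizes of the jumps, is $c$. The resulting profile $G_k$ equals $G_{k-1}$ at distance more than $\rho_k^3$ from $\cC_{k-1}$.

For $k\ge1$, the profile $G_k$ has at most $e^{B_k}/4$ corners. They are separated by at least $\rho_k^4$, and the slope jumps by at most $\delta_k$ at each one. The $G_k$ converge uniformly to a profile $G$ with $\Lip G\le\alpha$. Put
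\[
\Gamma_k=\{x:\dist(x,\cC_{k-1})\le2\rho_k^3\},\qquad U_k=\{x:\dist(x,\cC_{k-1})\le\rho_k\}.
\]
Then $U_{k+1}\subset\Gamma_k\subset U_k$, and $G=G_{k-1}$ outside $\Gamma_k$. In particular, slopes of level at least $k$ occur only in $\Gamma_k$.

An interval of length at most $\rho_{k+1}$ meets at most one component of $\Gamma_{k+1}$. On that component, $G'$ lies between the two adjacent slopes of $G_k$. So the essential oscillation of $G'$ on the interval is at most
\[
\delta_k=2\alpha\rho_{k+2}^{\beta},\qquad\beta=D^{-9}\log2 .
\]
Hence $G\in C^{1,\beta}$. Our profile is $F=G+\theta$ for a constant $\theta\in I_0=[0,\rho_0]$. It tends uniformly to $F_\alpha$ as $B\to\infty$.

\subsection{Slow recurrence}

For an orbit segment $x_1,\dots,x_n$, let $N_j$ be the number of $i$ with $x_i\in U_j$.

\begin{lemma}\label{lem:rec}
There is $\theta\in I_0$ such that every orbit segment of length $n$ of the map with profile $G+\theta$ satisfies
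\begin{equation}\label{eq:rec}
\sum_{j=1}^kB_jN_j\le\frac n{2D^6}+5B_k
\end{equation}
for all $k\ge1$.
\end{lemma}

\begin{proof}
Represent $\T$ by a half-open unit interval that starts at the left endpoint of a component of $U_1$. An orbit then satisfies
\[
x_{i+1}=x_{i-1}+G(x_i)+\theta-p_i,
\]
where the integer $p_i$ takes at most $\alpha$ values. The \emph{$k$-cells} are the components of $U_k$, which we call \emph{marked}, and the components of $U_j\setminus U_{j+1}$ for $0\le j<k$, where $U_0=\T$. On an unmarked $k$-cell, $G$ is affine with a slope of level at most $k-1$. There are four $1$-cells. For $k\ge2$, an unmarked $(k-1)$-cell is a $k$-cell, and a marked one splits into at most $e^{B_k}$ $k$-cells.

The \emph{$k$-code} of an orbit segment lists, for each $i$, the integer $p_i$ and the $k$-cell of $x_i$. It determines $N_1,\dots,N_k$. Let $\cL_k(I)$ be the set of $k$-codes, of all lengths $n\ge0$, that occur for some $\theta\in I$. Give a code the weights
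\[
m_k^\circ=(8\alpha)^{-n}\exp\Big(\frac1{10}\sum_{j=1}^{k-1}\lambda_jN_j\Big),\qquad m_k=m_k^\circ\exp\Big(\frac15\lambda_kN_k\Big).
\]
Both are multiplicative under concatenation. We construct closed intervals $I_0\supset I_1\supset\cdots$ with $|I_k|=\rho_k$ and
\begin{equation}\label{eq:gen}
\sum_{\cL_k(I_k)}m_k\le e^{\lambda_k/2}\qquad(k\ge1).
\end{equation}
Keeping one term of the sum and dividing the exponents by $D^7$ gives \eqref{eq:rec} at level $k$ for all $\theta\in I_k$, provided that $D\ge20\log(8\alpha)$. The common point of the $I_k$ then proves the lemma.

Suppose that $I_{k-1}$ has been constructed. We first note that
\begin{equation}\label{eq:gen0}
\sum_{\cL_k(I_{k-1})}m_k^\circ\le e^{\lambda_{k-1}/2}.
\end{equation}
For $k=1$ the sum is at most $\sum_n2^{-n}=2$. For $k\ge2$, a $(k-1)$-code has at most $e^{B_kN_{k-1}}\le e^{\lambda_{k-1}N_{k-1}/10}$ refinements, so \eqref{eq:gen0} follows from \eqref{eq:gen} at level $k-1$.

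Next we show that three marks nearly determine $\theta$. Consider a code in $\cL_k(I_{k-1})$ with exactly three marked times $i_1<i_2<i_3$. Let $w'$ and $w''$ be the words of slopes strictly between $i_1$ and $i_2$, and strictly between $i_2$ and $i_3$. They belong to $\cA_{k-1}$, by \eqref{eq:rec} at the lower levels. Suppose that the code occurs for both $\theta$ and $\theta+\vartheta$, and let $y_i$ be the difference of the two orbits. Then $|y_i|\le2\rho_k$ at the marked times, and
\[
y_{i+1}-y_{i-1}=\begin{cases}s_iy_i+\vartheta&\text{at unmarked times},\\ \vartheta+O(\alpha\rho_k)&\text{at }i=i_2,\end{cases}
\]
where $s_i$ is the slope on the cell of $x_i$. Solve the first equation on each side of $i_2$ and use Lemma~\ref{lem:slopes}(i). This gives
\[
y_{i_2-1}=-\vartheta(H_{w'}^{-1}\one)_{|w'|}+O(e^{B_k}\rho_k),\qquad y_{i_2+1}=-\vartheta(H_{w''}^{-1}\one)_1+O(e^{B_k}\rho_k).
\]
The equation at $i_2$ becomes $\vartheta\,\Theta(w',w'')=O(e^{B_k}\rho_k)$. By Lemma~\ref{lem:slopes}(iii), $|\vartheta|\le e^{3B_k}\rho_k$.

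The interval $I_{k-1}$ contains at least $\rho_{k-1}/(2\rho_k)$ nonoverlapping closed intervals of length $\rho_k$. A code with exactly three marks occurs in at most $e^{4B_k}$ of them. By \eqref{eq:gen0} and averaging, one of these intervals, which we call $I_k$, satisfies
\[
\sum_{\cL_k(I_k),\ N_k=3}m_k\le\frac{2\rho_k}{\rho_{k-1}}\,e^{4B_k}\,e^{3\lambda_k/5}\,e^{\lambda_{k-1}/2}\le\frac12 .
\]
Every code in $\cL_k(I_k)$ is a concatenation of codes in $\cL_k(I_k)$ with exactly three marks, followed by one with at most two marks. Summing the geometric series and using \eqref{eq:gen0} again,
\[
\sum_{\cL_k(I_k)}m_k\le2e^{2\lambda_k/5}e^{\lambda_{k-1}/2}\le e^{\lambda_k/2}.\qedhere
\]
\end{proof}

Fix this $\theta$. We record two consequences of \eqref{eq:rec}.
\begin{itemize}
\item[(R1)] An orbit visits $U_k$ at most five times in any $B_{k+6}$ consecutive steps.
\item[(R2)] The word $w$ of an orbit segment that avoids $\Gamma_{k+1}$ belongs to $\cA_k$. If $|w|\ge B_{k+2}$, then $w$ has a clean prefix of length at least $|w|/2$.
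\end{itemize}
The last assertion is an instance of Pliss's argument \cite{Pliss}. Choose the prefix $v$ that maximizes $|v|/D-\sum_jB_j\#_j(v)$. It is clean by maximality. By \eqref{eq:rec} the maximum is at least $|w|/(2D)$, so $|v|\ge|w|/2$.

\subsection{Proof of Lemma~\ref{lem:holder}}

We verify the hypotheses of Proposition~\ref{prop:crit} with $A=\alpha$. For $k\ge1$ put
\[
\eps_k=\rho_k^2,\qquad n_k=B_{k+3},\qquad\eta_k=e^{-B_{k+5}},\qquad L_k=B_{k+6}.
\]

\emph{The scale $k=0$.} Take $n_0=1$, $Q_0=2$, $J_0=\alpha-1$, $c_0=1$ and $\omega_0=4\rho_1^3$. Choose $\eps_0\le1/4$ and $\eta_0$ small, depending only on $\alpha$. A segment of length at most $\eps_0$ lies over at most one component of $\Gamma_1$, so (H1) holds. Condition (H2) holds for $\alpha$ and $B$ large. For $\sigma>\eps_1$, the two components of $\Gamma_1$ are shorter than $\sigma$. Lemma~\ref{lem:nash} then provides $L_0$ and $\sigma_0\le\eps_0$, and (H3) holds with $\gamma_0=L_0^{-1}\log2$. The constants $\eps_0,\gamma_0,\sigma_0$ do not depend on $B$. For large $B$ we have $\eps_1<\sigma_0$ and $\eta_1\le\eta_0$.

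\emph{Conditions (H1) and (H2) for $k\ge1$.} Let $|W|\le\eps_k$, and fix a point of $W$. For $i<n_k$, the set $T^iW$ has diameter at most $(1+\alpha)^{n_k}\rho_k^2\le\rho_k/4$. By (R1), the orbit of the chosen point is outside $U_k$ at all but five of these times. At each such time, $T^iW$ lies over a single component of $\R\setminus\Gamma_k$, where we lift the layers to $\R$. At each of the remaining times, it lies over at most $e^{B_k}$ components of $\R\setminus\Gamma_{k+1}$.

The points of $W$ that follow a given sequence of components of $\R\setminus\Gamma_{k+1}$ form an interval, because the constraints are affine. So for each $i\le n_k$, the points that avoid $\Gamma_{k+1}$ before time $i$ form at most $Q_k=e^{5B_k}$ intervals (rounded down to an integer). By (R2) and Lemma~\ref{lem:dir}, $x_i$ is affine on each of them, with slope of modulus at least $c_k=e^{-2B_{k+1}}$. The points that enter $\Gamma_{k+1}$ before time $n_k$ therefore have total length at most
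\[
\omega_k=4n_kQ_ke^{B_k}c_k^{-1}\rho_{k+1}^3\le(\kappa/Q_k)^4\eps_{k+1}.
\]
We regard each remaining interval as a piece whose word is the clean prefix $w$ given by (R2). Then $r_w\in\cR$, and
\[
|J_w(r)|\ge c_k(\alpha/2)^{n_k/2}\ge e^{10n_k}=:J_k .
\]
This proves (H1). Since $E_k\le e^{n_k}$ and $E_kC_k^2\le e^{B_{k+4}}$, (H2) holds as well.

\emph{Condition (H3) for $k\ge1$.} Let $\sigma\le\rho_k^2$ and $L=L_k$, and fix $z$. By (R1), among the times $0,\dots,L-1$ there is a run of at least $L/7+1$ consecutive times at which the orbit of $z$ is outside $U_k$. Let $i$ be its first time. By (R2), the word of the run begins with $s_1w'$, where $w'$ is clean and $|w'|\ge L/14$. Lemma~\ref{lem:dir} gives $|J_{w'}(0)|\ge e^{4L}$. Put $n=|w'|+1$.

By \eqref{eq:dev}, we have $|Z_i-T^iz|\le\rho_k^{3/2}$ outside an event of probability $8L(1+\alpha)^L\rho_k^{1/2}$. When this bound holds, the first $n$ points of the orbit of $Z_i$ have word $s_1w'$ and lie at distance at least $\rho_k/2$ from $\Gamma_k$. Now $g_m(z)=\EE\,(P^ng_{m-i-n})(Z_i)$. Applying \eqref{eq:smooth} with $d=\rho_k/2$, and the maximum principle on the exceptional event, we obtain
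\[
\eta_k^{-1}\sigma^{1/2}|g_m(z)|\le\Big(\eta_k^{-1}(e^{-2L}+\rho_k)+24L(1+\alpha)^L\rho_k^{1/2}\Big)\|g_{m-i-n}\|_*\le e^{-L}\|g_{m-i-n}\|_* .
\]
Also $\eta_k^{-1}\sigma^{1/2}\le\eta_k^{-1}\rho_k\le e^{-L}$. Thus (H3) holds, and Proposition~\ref{prop:crit} completes the proof. \qed

\appendix
\section{Determinant estimates}

For $w=s_1\cdots s_n$, expansion along the last row gives
\[
M_w(1,0)=\big(K(s_1\cdots s_n),\,K(s_1\cdots s_{n-1})\big),\qquad J_w(r)=K(w)+rK(s_2\cdots s_n).
\]
In particular $|K(w)|\le(1+\alpha)^n$. By Cramer's rule,
\begin{equation}\label{eq:cramer}
|H_w^{-1}(i,j)|=|H_w^{-1}(j,i)|=\frac{|K(s_1\cdots s_{i-1})\,K(s_{j+1}\cdots s_n)|}{|K(w)|}\qquad(i\le j).
\end{equation}
By this symmetry, every singular value of $H_w$ is at least $\|H_w^{-1}\|^{-1}$.

\begin{proof}[Proof of Lemma~\ref{lem:slopes}]
For $k=0$, diagonal dominance gives $\|H_w^{-1}\|\le1/(\alpha-2)$, which implies (i)--(iii). Let $k\ge1$, and assume the lemma at the lower levels. The letter $C$ denotes absolute constants, which do not depend on $C_*$.

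\emph{Short words.} Call $w\in\cA_k$ \emph{short} if $|w|\le3B_k$. Then $\sum_jB_j\#_j(w)<6B_k$, so $w$ has at most five letters of level $k$. Give weight $1$ to the letters of level $0$, and weight $e^{-B_j}$ to those of level $j\ge1$. The total weight of all letters is at most $3$, and each short word has product weight at least $e^{-6B_k}$. Hence there are at most $e^{10B_k}$ short words.

For short $w,w',w''$, regard
\[
K(w)\qquad\text{and}\qquad K(w')K(w'')\Theta(w',w'')
\]
as polynomials in $t_k$. Their degrees are at most the number of letters of level $k$ involved, which is at most $10$. We compute the coefficient of that degree. For $K(w)$, it is the product of the determinants of the subwords that remain when the letters of level $k$ are deleted. As $t_k\to\infty$, the matrix $H_w^{-1}$ converges to the block diagonal matrix formed from the inverses for these subwords, with zeros at the deleted indices. So for the second polynomial the coefficient is a product of at most twelve such determinants, times $\Theta(\tilde w',\tilde w'')$. Here $\tilde w'$ is the longest suffix of $w'$, and $\tilde w''$ the longest prefix of $w''$, with no letter of level $k$. By (ii) and (iii) at level $k-1$, each coefficient has modulus at least $e^{-14B_k}(\alpha/2)^n$, where $n$ is the total length of the words.

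These polynomials have at most $e^{21B_k}$ roots in all. Choose $t_k\in(0,\delta_k)$ at distance at least $e^{-23B_k}$ from every root, avoiding also the finitely many values for which two levels would overlap. Since $n\le6B_k$, we have $(\alpha/2)^n\ge e^{-CB_k}(1+\alpha)^n$. Using \eqref{eq:cramer}, we conclude that for short words
\begin{equation}\label{eq:short}
|H_w^{-1}(i,j)|\le e^{CB_k}\alpha^{-|i-j|},\qquad|\Theta(w',w'')|\ge e^{-CB_k}.
\end{equation}

\emph{Proof of (i).} Let $w\in\cA_k$ and $H_wy=b$. For each $i$, restrict the equation to the indices within distance $B_k$ of $i$. They carry a short word, so \eqref{eq:short} gives
\[
|y_i|\le3e^{CB_k}\|b\|_\infty+2e^{CB_k}\alpha^{-B_k}\|y\|_\infty .
\]
For large $\alpha$ the last coefficient is at most $1/2$. This proves (i) with $C_*=C+1$.

\emph{Proof of (iii).} Truncate $w'$ to its last $B_k$ letters and $w''$ to its first $B_k$ letters, if they are longer. By (i) and \eqref{eq:short}, this changes $\Theta$ by at most $2e^{(C+C_*)B_k}\alpha^{1-B_k}\le\frac12e^{-CB_k}$. So (iii) follows from \eqref{eq:short} when $D\ge C+1$.

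\emph{Proof of (ii).} For $1\le j\le k$, replace every letter of $w$ of level at least $j$ by $\alpha$. This gives a word in $\cA_{j-1}$, and it changes $H_w$ by a matrix of rank at most $\#_j(w)$. Hence at most $\#_1(w)$ singular values of $H_w$ are less than $\alpha-2$. For $2\le j\le k$, at most $\#_j(w)$ are less than $e^{-C_*B_{j-1}}$. By (i), none is less than $e^{-C_*B_k}$. Multiplying the singular values gives
\[
|K(w)|\ge(\alpha-2)^{|w|}\exp\Big(-(C_*+1)\sum_{j=1}^kB_j\#_j(w)\Big).
\]
For large $D$, admissibility now implies (ii).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dir}]
Let $v$ be a clean word whose highest level is $j\ge1$. Write $v=v'v''$, where $v''$ is the longest suffix with all levels less than $j$. Then $v''$ is clean, and $|v''|+1\ge B_{j+1}$. Compute the determinant of the two vectors $M_v(1,0)$ and $M_{v''}(1,0)$, and use \eqref{eq:cramer} with $i=|v'|$. This gives
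\[
|r(v)-r(v'')|=\frac{|H_v^{-1}(i,i)|}{K(v'')^2}\le e^{(C_*+2)B_j}(\alpha/2)^{-2|v''|}\le e^{-B_{j+1}}.
\]
By iteration, for each $k\ge0$, every $r\in\cR$ is within $2e^{-B_{k+2}}$ of $r(v)$ for some clean $v\in\cA_k$. For $k=0$ we have $|r(v)|\le1/(\alpha-1)$, so $\cR\subset[-1,1]$.

Now let $w\in\cA_k$ be nonempty, and put $a=H_w^{-1}(1,1)$, so that $J_w(r)=K(w)(1+ra)$. For clean $v\in\cA_k$, the word $vw$ belongs to $\cA_k$. The diagonal entry of $H_{vw}^{-1}$ at the first letter of $w$ equals $a/(1+r(v)a)$. By Lemma~\ref{lem:slopes}(i),
\[
1\le|1+r(v)a|+|a|\le(1+e^{C_*B_k})\,|1+r(v)a| .
\]
Since $|a|\le e^{C_*B_k}$, the approximation above gives $|1+ra|\ge e^{-B_{k+1}}$ for all $r\in\cR$. Together with Lemma~\ref{lem:slopes}(ii), this proves the lemma.
\end{proof}

\end{document}
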